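\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\lev}{\mathrm{lev}}
\DeclareMathOperator{\dv}{div}
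\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Subvarieties of strata of Abelian differentials]
{On the Kodaira dimension of subvarieties of strata of Abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue for Abelian differentials of Weissauer's theorem on subvarieties of the Siegel modular variety. Let $Z$ be a subvariety of codimension~$r$ in any projectivized stratum of holomorphic differentials of genus~$g$ with labeled zeros. If $g\geq c\,(r+1)$ for an absolute constant~$c$, then $Z$ is of general type, unless its differentials are anti-invariant under an involution. In this range the loci defined by such an involution are uniruled.

We also bound the covering genus of $Z$ from below linearly in~$g$, and we determine the maximal dimension of a uniruled subvariety of the minimal strata in large genus.
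\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

For a partition $\mu=(m_1,\dots,m_n)$ of $2g-2$ into positive integers, let $\cP=\bP\Omega\cM_{g,n}(\mu)$ be the moduli space of pointed complex curves $(X,z_1,\dots,z_n)$ such that $\sum m_iz_i$ is the divisor of an Abelian differential~$\omega$. This projectivized stratum has dimension $2g-2+n$, and its components were classified in~\cite{KZ}.

The strata are uniruled in small genus (\cite{Bar}, \cite{Bud}). In large genus, general type was shown by Gendron for $n=g-1$ \cite{Gen}. Chen, Costantini and M\"oller \cite{CCM} treated strata with few zeros or with zeros of equal order, excluding even spin, and Bud, Chen and M\"oller \cite{BCM} treated the even minimal strata. Such results say that the general differential of type~$\mu$ cannot be written down with free parameters. They leave open how large a family of type~$\mu$ with free parameters can be.

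For abelian varieties, Weissauer \cite{Wei} proved that every subvariety of $\mathcal{A}_g$ of codimension at most $g-13$ is of general type. For curves, Farkas \cite{Far} recently showed that a subvariety of $\cM_g$ of codimension~$r$ is not uniruled if $g>1250\,r$, addressing a question attributed to Schreyer. For the strata a statement of this kind must allow exceptions. We call an irreducible component of the closed set
\[
\{(X,\mathbf{z},\omega)\in\cP \,:\, \iota^*\omega=-\omega \text{ for some involution } \iota \text{ of } X\}
\]
a \emph{Prym locus}. These loci consist of canonical double covers of quadratic differentials, and they include the hyperelliptic components. Our main result is that there are no other exceptions.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $\mu$ be any holomorphic signature in genus $g$ and let $Z\subset\bP\Omega\cM_{g,n}(\mu)$ be an irreducible subvariety of codimension~$r$ with $g\geq c\,(r+1)$.
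\begin{itemize}
\item[(i)] If $Z$ is not contained in a Prym locus, then $Z$ is of general type.
\item[(ii)] If $Z$ is a Prym locus, then $Z$ is uniruled.
\end{itemize}
\end{theorem}

Birational properties always refer to coarse moduli spaces. Since $\dim\cP<4g$, the range of codimensions is optimal up to the constant. The proof also controls the \emph{covering genus}, the least genus of a family of curves covering~$Z$.

\begin{theorem}\label{thm:covgen}
For a suitable $c$, every $Z$ as in Theorem~\ref{thm:main}~(i) has covering genus at least $g/c$.
\end{theorem}

The case $r=0$ says that in large genus all non-hyperelliptic components of all strata are of general type. If some odd number occurs an odd number of times in~$\mu$, then there are no Prym loci, and Theorem~\ref{thm:main} has no exceptions at all. At the other extreme, Prym loci of small codimension make the theorem sharp.

\begin{cor}\label{cor:minimal}
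Let $g$ be large and consider a non-hyperelliptic component of $\bP\Omega\cM_{g,1}(2g-2)$. All its divisors are of general type. The maximal dimension of a uniruled subvariety is $2g-5$ if the spin parity of the component equals that of $\lfloor (g+1)/2\rfloor$, and it is $2g-3$ otherwise.
\end{cor}

The exceptions in Theorem~\ref{thm:main} are the loci that appear in the classification of affine invariant subvarieties of high rank by Apisa and Wright \cite{AW}, although here $Z$ is an arbitrary algebraic subvariety.

\medskip
In \cite{CCM} the canonical class of a stratum is decomposed using a Brill--Noether divisor and a generalized Weierstrass divisor. For a subvariety two new obstacles appear.

First, $Z$ may lie in both divisors. In Section~\ref{sec:curves} we show that the linear series on the general curve of~$Z$ can be special only to an extent $O(r+1)$. Excess sections would produce functions with $dh=u\,df$, that is, Legendrian curves, and these have at most $g$ moduli. In Section~\ref{sec:ineq} we deduce that the inequalities provided by the two divisors survive on~$Z$ with a small error. For the first we borrow Aprodu's device of gluing pairs of general points \cite{Apr}. The second is modeled on \cite[Section~7]{CCM}, and it is insensitive to the spin parity.

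Second, the conormal sheaf of $Z$ could absorb all the positivity of the cotangent bundle of the stratum. In Section~\ref{sec:cotangent} we exclude this by combining period coordinates with the Ax--Schanuel theorem: a subsheaf of very large slope would be almost flat, and no algebraic subsheaf is almost flat.

Section~\ref{sec:ages} deals with automorphisms and rests on the local analysis of \cite{CCM}. The pieces are assembled in Section~\ref{sec:gentype}. We have not computed the constant~$c$, and we do not treat meromorphic differentials or unlabeled zeros.

\subsection*{Conventions}
Throughout, $Z\subset\cP$ is irreducible of codimension~$r$, and $\ep=(r+1)/g$ is assumed to be smaller than a suitable absolute constant. In particular $g$ is large. All constants implicit in $O(\cdot)$ are absolute.

\section{The general curve of a large subvariety}\label{sec:curves}

In this section $(X,\mathbf{z},\omega)$ is a geometric generic point of $Z$ over a countable field of definition. Any finite collection of functions, differentials and maps on~$X$ is then the generic member of a family over a smooth variety dominating~$Z$. Forgetting the marked points shows that
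\begin{equation}\label{eq:moduli}
\text{$X$ depends on at least $2g-2-r$ moduli.}
\end{equation}
Our goal is the following statement.

\begin{prop}\label{prop:generic}
Suppose that $Z$ is not contained in a Prym locus.
\begin{itemize}
\item[(i)] The curve $X$ has no non-trivial automorphism and no map of degree at least two onto a curve of positive genus.
\item[(ii)] We have $\gon(X)\geq (g-r)/2-O(1)$. If $0\leq D\leq \dv\omega$ and $h^0(D)\geq2$, then $h^0(K_X-D)\leq r+O(1)$.
\item[(iii)] There is an integer $m=O(r+1)$ with $g+m$ odd such that gluing $m$ general pairs of points of $X$ gives a curve outside the Brill--Noether divisor of $\ol{\cM}_{g+m}$, the closure of the locus of gonality at most $(g+m+1)/2$.
\end{itemize}
\end{prop}

\subsection{Conormal vectors}

Write $\Sigma=z_1+\dots+z_n$ and $E=H^0(K_X)$. The cotangent space of $\cM_{g,n}$ is $H^0(2K_X+\Sigma)$. Let $N_{\cP}\subset N_Z$ be the conormal spaces of $\cP$ and $Z$ in it. They have dimensions $g-1$ and $g-1+r$.

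We call a pair $(f,P)$ \emph{admissible} if $f$ is a non-constant function on $X$ and one of the following holds.
\begin{itemize}
\item[(a)] The polar divisor $A$ of $f$ is reduced and disjoint from $\Sigma$, and $P=H^0(K_X-2A)$.
\item[(b)] We have $f\in H^0(\cO(D))$ for some $0\leq D\leq\dv\omega$, and $P=H^0(K_X-D)$.
\end{itemize}
In both cases
\begin{equation}\label{eq:conormal}
P\cdot df\,\subset\, N_Z\,.
\end{equation}
Indeed, spread $f$ out to a family $\cX\to T$. For $\eta\in P$ the product of $\eta$ with the absolute differential of $f$ is a regular section of $\Omega^1_{\cX}(\log\Sigma)|_X\otimes K_X$ lifting $\eta\,df$. Hence $\eta\,df$ is killed by the connecting map $H^0(2K_X+\Sigma)\to H^1(K_X)\otimes\Omega^1_T$, which is dual to the Kodaira--Spencer map.

The same argument applies at every point of $\cP$ to the functions $\eta/\omega$ with $\eta\in E$. Comparing dimensions, we find
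\[
N_{\cP}=\nabla E\,,\qquad\text{where}\quad \nabla\eta=\omega\,d(\eta/\omega)\,.
\]

\begin{lemma}\label{le:mult}
At any point of $\cP$ whose curve is not a double cover, and for any non-zero $\eta\in H^0(K_X+\Sigma)$, the image of $\eta E$ in $H^0(2K_X+\Sigma)/N_{\cP}$ has dimension at least $g/4$.
\end{lemma}

\begin{proof}
Otherwise $U=\{\eta'\in E:\nabla\eta'\in\eta E\}$ has dimension at least $3g/4$. It defines a map to $\bP^s$ with $s\geq 3g/4-1$. This map has degree less than three onto its image, so it is birational. The image has degree $d\leq 2g-2$, and Castelnuovo's bound gives
\[
p_a\,\leq\,\max(d-s,\,2d-3s+1)\,\leq\, 7g/4\,.
\]
By Clifford's theorem the base divisor $\sum b_xx$ of $U$ has degree at most $g/2$.

Let $\sum\rho_xx$ be the divisor of $\eta$ as a section of $K_X+\Sigma$, and let $\delta_x$ be the $\delta$-invariant of the branch of the image at~$x$. In a coordinate with $\omega=t^mdt$ we have $\nabla(t^jdt)=(j-m)t^{j-1}dt^2$. Note that $\omega\in U$. If $x\notin\Sigma$, the elements of $U$ lie in $\bC\omega+O(t^{\rho_x+1})$, so $\delta_x\geq\rho_x$. If $x\in\Sigma$, they lie in $\bC\omega+O(t^{\rho_x})$, so $b_x\geq\min(\rho_x,m)$ and $\delta_x\geq\rho_x-m-1$. In all cases $\rho_x\leq 2b_x+\delta_x$. Summing over $x$ gives $p_a\geq g+\sum\delta_x\geq 2g-1$, a contradiction.
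\end{proof}

\subsection{Covers}

\begin{lemma}\label{le:prym}
Consider a Prym locus whose general involution has a quotient of genus $\gamma$ and swaps $n'$ pairs of zeros. Its codimension is $n-n'-1+2\gamma$, which is at least $n/2-1+2\gamma$. If the codimension is at most $\ep g$, the locus is uniruled.
\end{lemma}

\begin{proof}
The differential $\omega^2$ descends to a non-square quadratic differential $q$ on the quotient $X'$, with $2g+2-4\gamma$ singularities of odd order and $n'$ zeros of even order. The projectivized stratum of $q$ has dimension $2g-1-2\gamma+n'$, which gives the codimension.

Now fix $X'$ and the zeros of $q$. There are at least $2g+2-4\gamma-n$ simple poles, and they are unlabeled. They form the divisor of a general section $\sigma$ of a fixed line bundle on~$X'$. Labeling the zeros of $\omega$ amounts to choosing square roots of the values of $\sigma$ at the $n'$ zeros of even order. These values are independent linear forms in $\sigma$, because the degree of the line bundle is much larger than $2\gamma+n'$. We obtain a unirational subvariety of positive dimension through the general point.
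\end{proof}

\begin{lemma}\label{le:covers}
If $Z$ is not contained in a Prym locus, then $X$ is not a double cover and has no map of degree at least two onto a curve of positive genus.
\end{lemma}

\begin{proof}
Let $X\to X'$ have degree $k\geq2$ and let $\gamma$ be the genus of $X'$. For $\gamma\geq1$ such curves have at most $2g-2-(2k-3)(\gamma-1)$ moduli. Hence $\gamma\leq r+1$ by~\eqref{eq:moduli}.

Suppose $k=2$, with involution $\iota$. The anti-invariant holomorphic quadratic differentials form a subspace of $N_Z$ of dimension $g-2+\gamma$. So the $\eta\in E$ for which $\nabla\eta$ is anti-invariant form a space of dimension at least $g-1-r>\gamma$. This space contains a non-zero anti-invariant $\eta$, and then
\[
0=\nabla\eta+\iota^*\nabla\eta=\eta\; d\log(\iota^*\omega/\omega)\,.
\]
Thus $\iota^*\omega=\pm\omega$, and the sign is positive by hypothesis. It follows that $\dim Z\leq(2g-1-\gamma)+(\gamma-1)$, that is, $r\geq n$. But $\omega$ vanishes at all $2g+2-4\gamma$ fixed points of~$\iota$, a contradiction.

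Suppose now $\gamma\geq1$ and let $\eta\neq0$ be a holomorphic differential pulled back from~$X'$. The splitting of $H^1(X)$ persists along $Z$, so $\eta\eta'\in N_Z$ for all $\eta'\in E$ of trace zero. The image of $\eta E$ modulo $N_{\cP}$ then has dimension at most $\gamma+r$, contrary to Lemma~\ref{le:mult}.
\end{proof}

\subsection{Special linear series}

\begin{lemma}\label{le:legendre}
Let $(f,P)$ be admissible and let $\eta\in P$ satisfy $\eta\,df\in N_{\cP}$. Then $f$ and $\eta/\omega$ generate a proper subfield of $\bC(X)$.
\end{lemma}

\begin{proof}
Write $\eta\,df=\nabla\eta'$ and put $u=\eta/\omega$, $h=\eta'/\omega$, so that $dh=u\,df$. Spread these data out to $\cX\to T$. By admissibility, $\vartheta=dh-u\,df$ is a section of $\Omega^1_{\cX}(\log\Sigma)(\dv\omega)$, and it restricts to zero on the fibers. It is therefore a linear map from the tangent space of $T$ to the $g$-dimensional space $H^0(X,\cO(\dv\omega))$.

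Let $v$ be in its kernel. Using $f$ as a fiber coordinate we have $u=\partial h/\partial f$ and $\partial_vh=\vartheta(v)=0$, hence $\partial_vu=0$. So the image of $(f,u)\colon X\to\bP^1\times\bP^1$ does not move to first order in the direction~$v$. Since we are at a generic point of $T$, these images depend on at most $g$ parameters. By~\eqref{eq:moduli} the map $(f,u)$ is not birational onto its image.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Let $(f,P)$ be admissible. By~\eqref{eq:conormal} the subspace $P_0=\{\eta\in P:\eta\,df\in N_{\cP}\}$ has codimension at most~$r$. Only finitely many fields lie between $\bC(f)$ and $\bC(X)$. By Lemma~\ref{le:legendre} the space $\omega^{-1}P_0$ lies in a single proper one, and by Lemma~\ref{le:covers} this field is of the form $\bC(f_1)$. The functions in $\omega^{-1}P_0$ have poles bounded by $\dv\omega$. Hence
\[
\dim P\,\leq\, r+1+\frac{2g-2}{\gon(X)}\,.
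\]
For a pencil of degree $k=\gon(X)\geq3$, case (a) has $\dim P\geq g+2-2k$. This first gives $k\geq g/7$, and then $\dim P\leq r+15$ for every admissible pair. Both claims in~(ii) follow.

By Lemma~\ref{le:covers}, an automorphism of prime order would have a rational quotient. Its order would be at least $g/7$, so it would have $O(1)$ branch points, contrary to~\eqref{eq:moduli}. This proves~(i).

For (iii), fix $d\leq g-1$. Let $\mathcal{G}$ be the projective variety of pairs consisting of a pencil $\langle s,t\rangle\subset H^0(A)$ of degree $d$ and a point $[\rho]\in\bP H^0(K_X-2A)$. Send such a pair to $q=\rho\,(s\,dt-t\,ds)$. For general $s$ in the pencil we have $q=\eta\,df$ with $f=t/s$ and $\eta=\rho s^2$ as in case~(a). So this is a morphism $\mathcal{G}\to\bP N_Z$. It is finite, since $q$ determines $A$ and the divisor of the Wronskian up to finitely many choices, and the Wronski map on a Grassmannian is finite.

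If $q\in N_{\cP}$, then $f$ and the non-constant function $\eta/\omega$ lie in a proper subfield $\bC(f_1)$. Some fiber $D$ of $f_1$ then satisfies $D\leq\dv\omega$, and $h^0(D)\leq h^0(K_X-D)\leq r+O(1)$. Moreover $f$ and $\eta/\omega$ are rational functions of bounded degree in~$f_1$. So these $q$ depend on at most $r+O(1)$ parameters. As $\bP N_{\cP}$ has codimension $r$ in $\bP N_Z$, we get $\dim\mathcal{G}\leq d_0$ for some $d_0=2r+O(1)$. By the base point free pencil trick, the variety of base point free pencils of degree $d$ has dimension at most
\[
\max(2d-g-2,\;d_0)\,.
\]

Suppose that the glued curve lies in the Brill--Noether divisor, and set $k=(g+m+1)/2$. By \cite[Section~4]{HM} it carries a torsion free sheaf of rank one and degree at most $k$ with two independent sections. So for some $j\leq m$ there is a map $X\to\bP^1$ of degree $d\leq k-m+j$ that identifies the points in $j$ of the pairs. The pairs being general, the variety of such pencils of degree $d$ has dimension at least~$j$. Since $2d-g-2\leq 2j-m-1<j$, we get $j\leq d_0$ and $\gon(X)\leq(g+1-m)/2+d_0$. This contradicts~(ii) for a suitable $m=O(r+1)$.
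\end{proof}

\section{Restricting the logarithmic cotangent bundle}\label{sec:cotangent}

From now on $Z$ is not contained in a Prym locus. In this section we compare the log canonical class of $Z$ with that of the stratum. The result is Proposition~\ref{prop:restrict}.

\subsection{The boundary and the tautological classes}\label{sec:boundary}

Let $\ol{\cP}$ be the stack of projectivized multi-scale differentials \cite{BCGGM}. We follow the notation of \cite[Section~2]{CCM}. This stack is smooth and proper. Its normal crossing boundary consists of the horizontal divisor $D_h$ and of divisors $D_\Gamma$ indexed by two-level graphs. We write $p_e$ for the prong numbers of the edges of $\Gamma$, $\ell_\Gamma$ for their least common multiple and $v_\Gamma^\top$ for the number of top vertices. An orbifold chart has the form $\bA_{\rel}\times\bC_{\hor}\times\bC_{\lev}$. Its factors record level-wise periods, parameters for the horizontal nodes and level parameters $t_1,\dots,t_L$.

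Let $\lambda$ and $\delta=\delta_{\irr}+\delta_{\sep}$ be pulled back from $\ol{\cM}_g$, where $\delta_{\sep}=\sum_{i\geq1}\delta_i$. Let $\varpi$ be the sum of the $n$ pullbacks of the cotangent class of $\ol{\cM}_{g,1}$, and let $\delta_{\rt}=\sum_I\delta_{0,I}$ be the class of rational tails. Finally set
\[
\xi=c_1(\cO(-1)),\qquad \delta_h=[D_h],\qquad v=\sum_\Gamma\ell_\Gamma(v_\Gamma^\top-1)[D_\Gamma],\qquad \Lambda=\lambda+\varpi\,.
\]
The classes $\lambda$ and $\varpi$ are nef. Moreover $\Lambda$ is big on the closure of $Z$, because $\lambda$ is big on the image in $\ol{\cM}_g$ and $\varpi$ is big on the general fiber.

Let $N=2g+n-1$ and let $N_\Gamma^\bot$ be the unprojectivized dimension of the bottom level. By \cite[Theorem~1.1]{CMZ} the log canonical class of $\ol{\cP}$ is $K^{\log}=N\xi+\sum\ell_\Gamma N_\Gamma^\bot[D_\Gamma]$. The formulas of \cite[Section~6.1]{CCM} express the Arbarello--Cornalba class $\kappa_1+\psi$ as $(N-1)\xi+\sum\ell_\Gamma(N_\Gamma^\bot+v_\Gamma^\top-1)[D_\Gamma]$. Mumford's relation then gives
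\begin{equation}\label{eq:Klog}
K^{\log}=12\lambda-\delta+\varpi+\sum_I(|I|-1)\,\delta_{0,I}+\xi-v\,.
\end{equation}

Let $\cE$ be the bundle on $\ol{\cP}$ of $\bC^*$-invariant logarithmic one-forms on the unprojectivized stack. It is an extension of $\cO$ by $\Omega^1_{\ol{\cP}}(\log)$. In the interior, period coordinates identify it with $\cH\otimes\cO(-1)$, where $\cH$ is the flat bundle with fiber $H_1(X,\Sigma)=H^1(X\setminus\Sigma)$.

We recall a frame of $\cE$ at the boundary from \cite[Section~6]{CMZ}; see also \cite[Section~5]{Ben}. Let $W_i\subset H_1(X,\Sigma;\bQ)$ consist of the classes supported on level $-i$ or below. Put $T_i=t_0t_1^{\ell_1}\cdots t_i^{\ell_i}$, where $t_0$ is the overall scale and $\ell_j$ belongs to the $j$-th level passage. For $\gamma\in W_i$ one has
\[
\int_\gamma\omega=T_iF_\gamma+\sum_e n_e\, r_e\log s_e
\]
with $F_\gamma$ holomorphic. Here $s_e$ is the monomial smoothing the node~$e$, $r_e$ is the normalized period of its vanishing cycle, and $n_e$ is the intersection number of that cycle with~$\gamma$. The section of Deligne's extension attached to $\gamma$ is $\tilde\gamma=d\int_\gamma\omega-\sum n_e\log(s_e)\,dr_e$, and
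\begin{equation}\label{eq:frame}
T_i^{-1}\tilde\gamma=dF_\gamma+F_\gamma\, d\log T_i+\sum_e n_e\,(r_e/T_i)\,d\log s_e\,.
\end{equation}
At the center of the chart only the horizontal edges of level $-i$ contribute to the last sum. For classes crossing none of them, $F_\gamma$ restricts to a period of that level. So for a basis adapted to the filtration $W_\bullet$ the forms~\eqref{eq:frame} are a frame of~$\cE$. The vanishing cycles with $n_e\neq0$ lie in $W_i$. It follows that \emph{the flat connection has logarithmic poles in this frame}.

\subsection{Test curves}

A \emph{test curve} consists of a smooth projective variety $Y$, a generically finite dominant rational map $Y\dashrightarrow Z$, and a very general member $B$ of a family of smooth curves covering~$Y$. We require that the general member avoids any given subset of codimension two and meets any given reduced divisor transversally. We may therefore ignore subsets of codimension two in~$Y$.

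By Proposition~\ref{prop:generic} the map to $Z$ lifts generically to the stack~$\cP$. Let $\partial\subset Y$ be the reduced divisor along which this lift does not extend. Near $b\in B\cap\partial$ let $t$ be an equation of~$\partial$. After extracting a root $t^{1/e}$, the map lifts to an orbifold chart of $\ol{\cP}$ centered at the limit point. The lift intertwines the standard deck transformation with an element $\tau_b$ of the isotropy group.

Choose a frame $\phi_j$ of the pullback of $\cE$ such that $\phi_j$ has the same character as $t^{a_j}$, with $0\leq a_j<1$, and put $a_b=\sum_j a_j$. The invariant sections $t^{-a_j}\phi_j$ define an extension $\cE^+$ across~$\partial$. In the same way $\Omega^1_{\ol{\cP}}(\log)$ defines a subsheaf $\Omega^+\subset\cE^+$ with trivial quotient, and
\[
\deg_B\Omega^+=\deg_B\cE^+=K^{\log}\cdot B+\sum_b a_b\,.
\]
A logarithmic form with the character of $t^{a}$ is divisible by $t^{a}$. Hence pulling back forms gives a generically surjective map
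\begin{equation}\label{eq:pullback}
\Omega^+\longrightarrow\Omega^1_Y(\log\partial)
\end{equation}
whose kernel has rank~$r$.

\begin{prop}\label{prop:restrict}
For every test curve,
\[
(K_Y+\partial)\cdot B\,\geq\,(1-O(\ep))\Bigl(K^{\log}\cdot B+\sum_b a_b\Bigr).
\]
\end{prop}

\subsection{Algebraic sections are far from flat}

We use the Ax--Schanuel theorem in the following form (\cite[Theorem~1.1]{BT}; see also \cite{BCFN}). Consider an admissible graded polarizable variation of integral mixed Hodge structures on a smooth variety $Y_1$ with connected algebraic monodromy group~$G$. The Zariski closure of a flat leaf in the frame bundle is a $G$-torsor over~$Y_1$. Let $\mathcal{W}$ be an irreducible subvariety of this torsor, and let $\Phi$ be an irreducible analytic germ in the intersection of $\mathcal{W}$ with the leaf. If $\Phi$ has Zariski dense image in $Y_1$, then $\dim\mathcal{W}\geq\dim\Phi+\dim G$.

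\begin{lemma}\label{le:AS}
For any non-zero rational section $u$ of $\cH$ on $Y$, the Gauss--Manin derivative of $u$, viewed as a map $T_Y\to\cH$, has generic rank at least $g/4-r$.
\end{lemma}

\begin{proof}
In a flat local trivialization $u$ defines a map to a projective space. Let $\rho$ be its generic rank and $\Phi$ a general fiber, lying over a point $[u_0]$. Let $Y_1$ be the smooth locus of the Zariski closure of $\Phi$ and let $\rho_1$ be its codimension in~$Y$. Pass to a finite \'etale cover of $Y_1$ on which the monodromy group $G$ of $\cH$ is connected. Apply the theorem to the variety of frames that send $[u]$ to $[u_0]$. We obtain
\[
\rho-\rho_1\,\geq\,\dim G\cdot[u_0]\,.
\]
Put $\rho_2=g/4-r-\rho_1$. We may assume $\rho_2>0$, and it suffices to show that every closed $G$-orbit in $\bP\cH_y$ has dimension at least $\rho_2$, for general $y\in Y_1$.

The curve at $y$ is not a double cover, since double covers form a closed set not containing~$Z$. The Higgs field at a non-zero $\eta\in F^1\cH_y=H^0(K_X+\Sigma)$ is dual to the multiplication map $E\to T_y^*Y_1$ by~$\eta$. By Lemma~\ref{le:mult} it has rank at least~$\rho_2$.

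The $G$-invariants of $\cH_y$ form a constant subvariation by the theorem of the fixed part \cite{SZ}. If non-zero, they would contain a non-zero flat vector of $F^1$, which we have just excluded. Now consider a line fixed by a Borel subgroup. Since $G$ acts trivially on $\cH_y/H^1(X)$ and has no invariants, this line lies in $H^1(X)$. It is thus a highest weight line of an isotypic component $I\subset H^1(X)$.

By \cite{Del} the component $I$ is a complex subvariation. After complex conjugation, which preserves dimensions of orbits, we may assume $I\cap E\neq0$. The stabilizer of $E$ in $G$ is parabolic, so $I\cap E$ contains a highest weight vector~$\eta$. The local period map of $H^1(X)$ takes values in a single $G$-orbit. Hence the orbit of $[\eta]$ has dimension at least the rank of the Higgs field at~$\eta$, which is at least $\rho_2$. All closed orbits in $\bP I$ are isomorphic, and the lemma follows.
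\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:restrict}]
We use slopes and Harder--Narasimhan filtrations on $Y$ with respect to the movable class of~$B$. Maximal slopes add under tensor products \cite{GKP}. Put $d=\deg_B\cE^+$ and $k=(K_Y+\partial)\cdot B$.

The logarithmic cotangent bundle of $\ol{\cM}_{g,n}$ is nef by \cite[Section~4]{Kol}. On a finite cover of $B$ it maps generically onto $\Omega^+$. So all Harder--Narasimhan slopes of $\Omega^+$, of $\cE^+$ and of $\Omega_Y^1(\log\partial)$ are non-negative.

Let $U\subset\cE^+$ be the maximal destabilizing subsheaf and suppose that its slope $a$ is positive. Let $U'\subset\cE^+$ and $\cF\subset\Omega^1_Y(\log\partial)$ be the steps of the filtrations formed by the slopes greater than $a/3$. Their ranks are at most $3d/a$ and $3k/a$. The connection has logarithmic poles on $\cE^+$ as well, and twisting by a line bundle does not affect second fundamental forms. So it induces a linear map
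\[
U\longrightarrow(\cE^+/U')\otimes\bigl(\Omega_Y^1(\log\partial)/\cF\bigr)\,.
\]
The target has maximal slope at most $2a/3$, so this map vanishes. The derivative of a rational section of $U$ therefore has rank at most $3(d+k)/a$. By Lemma~\ref{le:AS} we get $a\leq 15(d+k)/g$.

The kernel of~\eqref{eq:pullback} has degree at most $ra$. Thus $k\geq d-15\ep(d+k)$, as claimed.
\end{proof}

\section{Two inequalities for the tautological classes}\label{sec:ineq}

Fix a test curve $B$. From here on we use the same letter for a class and for its degree on~$B$. Let $\Pi$ be the set of $b\in B\cap\partial$ whose limit is an interior point with an involution as in the definition of Prym loci, such that the quotient genus satisfies $\gamma+n\leq g/20$. Put $p=\sum_{b\in\Pi}1/\ord(\tau_b)$.

\begin{prop}\label{prop:ineq}
For every test curve,
\begin{align}
\delta_{\irr}+6\,\delta_{\sep}&\,\leq\,6\lambda+O(\ep\Lambda)\,,\label{eq:BN}\\
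\delta_h+4v+2g\,p&\,\leq\,4\lambda+3\varpi+4\xi+O(\ep\Lambda)\,.\label{eq:W}
\end{align}
\end{prop}

\subsection{Auxiliary sections}

Choose a finite cover $B'\to B$ that maps to $\ol{\cP}$. Let $\pi\colon\cX\to B'$ be the relatively minimal regular model of the family of unpointed curves. It is semistable. Denote by $K$ its relative canonical class, by $F$ a fiber, by $S_i$ the sections given by the zeros, and put $S=\sum S_i$. The $S_i$ may meet each other.

All degrees, lengths and numbers of nodes are divided by the degree of $B'\to B$, so we may enlarge $B'$ freely. The class $K$ is nef, with $K^2=12\lambda-\delta$ and $K\cdot S=\varpi$.

\begin{lemma}\label{le:sections}
\begin{itemize}
\item[(i)] If $x_1,\dots,x_k$ are distinct sections with $k\leq2g-2$, then $2\sum_{i<j}x_i\cdot x_j\leq3\sum_i K\cdot x_i$. In particular $\delta_{\rt}\leq\frac32\varpi$.
\item[(ii)] For every separating node $e$ of a fiber choose a side $C_e$ of genus at most $g/2$. A section $x$ meets $C_e$ for at most $5\,K\cdot x$ nodes.
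\item[(iii)] After enlarging $B'$, there are arbitrarily many sections $x_j$ in general position on the generic fiber with $K\cdot x_j\leq(K+S)\cdot x_j\leq7\Lambda/g$.
\end{itemize}
\end{lemma}

\begin{proof}
Classes of fiber degree zero have non-positive square by the Hodge index theorem. For $D=\sum x_i$ apply this to $D-kK/(2g-2)$. We get $D^2\leq2K\cdot D$, which is~(i) because $x_i^2=-K\cdot x_i$. The bound for $\delta_{\rt}$ follows from $S_i\cdot S_j=\sum_{I\ni i,j}\delta_{0,I}$.

For (ii) let $\Delta=(2g-2)x-K$. The $C_e$ are mutually orthogonal of square $-1$, so
\[
\sum_e(\Delta\cdot C_e)^2\,\leq\,-\Delta^2\,\leq\,4g(g-1)\,K\cdot x\,.
\]
If $x$ meets $C_e$, then $\Delta\cdot C_e\geq g-1$.

For (iii), note that $H=K+S$ is nef, with $H\cdot F\geq2g-1$ and $H^2\leq12\lambda+4\varpi$. Also $\Lambda>0$. Take general very ample curves whose classes are close to the ray of $H$, and make them into sections by a base change.
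\end{proof}

\subsection{The Brill--Noether inequality}

\begin{proof}[Proof of \eqref{eq:BN}]
Take $m$ as in Proposition~\ref{prop:generic}~(iii) and sections $x_1,\dots,x_{2m}$ as in Lemma~\ref{le:sections}~(iii). Then $\sum K\cdot x_j=O(\ep\Lambda)$. Form the stable $2m$-pointed model and glue the sections in pairs. The resulting family of genus $g'=g+m$ is not contained in the Brill--Noether divisor, and its Hodge bundle still has degree~$\lambda$. Write $\delta'$ and $\delta'_{\sep}$ for its boundary degrees. The class of the divisor \cite{HM} gives
\[
(g'+3)\lambda\,\geq\,\frac{g'+1}{6}\,(\delta'-\delta'_{\sep})+(g'-1)\,\delta'_{\sep}\,.
\]
Gluing subtracts the cotangent classes $\psi_j$ from the boundary degree. By Lemma~\ref{le:sections}~(i) we have $\sum\psi_j\leq\sum K\cdot x_j+2\sum_{i<j}x_i\cdot x_j=O(\ep\Lambda)$, so $\delta'\geq\delta-O(\ep\Lambda)$. A node $e$ remains separating unless some $x_j$ meets $C_e$, so $\delta'_{\sep}\geq\delta_{\sep}-O(\ep\Lambda)$ by Lemma~\ref{le:sections}~(ii). Since $\delta\leq12\lambda$, the claim follows.
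\end{proof}

\subsection{The Weierstrass inequality}

\begin{proof}[Proof of \eqref{eq:W}]
The tautological differential gives a numerical equivalence
\[
K\equiv\xi F+\sum_im_iS_i+\sum_C\varphi(C)\,C\,,
\]
where $C$ runs over the components of the fibers. On a component of level $-i$ the number $\varphi(C)$ is the order of $T_i/t_0$. The function $\varphi$ is linear along the chains resolving the nodes, and constant along those of horizontal nodes. After a base change we may assume that the orders of all $T_i/t_0$ are even.

Split the zeros of odd order into pairs. For each pair $\{i,j\}$ choose $\epsilon_i=-\epsilon_j=\pm\frac12$, and put $\epsilon_i=0$ if $m_i$ is even. With $\alpha_i=m_i/2+\epsilon_i$ define
\[
L=\cO\Bigl(\sum_i\alpha_iS_i+\sum_C\lceil\varphi(C)/2\rceil\,C\Bigr)\equiv\frac{K-\xi F}{2}+\Delta\,,\qquad \Delta=\sum_i\epsilon_iS_i+\tfrac12C_{\mathrm{odd}}\,.
\]
Here $C_{\mathrm{odd}}$ is the sum of the components with $\varphi$ odd. The bundle $L$ has fiber degree $g-1$. We estimate $\deg R\pi_*L$ from both sides, on average over all choices of signs.

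\emph{Lower bound.} Riemann--Roch gives
\[
\deg R\pi_*L=\lambda-\frac{K^2}{8}+\frac{\Delta^2}{2}=\frac{\delta}{8}-\frac{\lambda}{2}+\frac{\Delta^2}{2}\,.
\]
The number $-C_{\mathrm{odd}}^2$ counts the nodes across which $\varphi$ changes parity, so it is at most $\delta-\delta_h$. The generic fiber is not hyperelliptic, so the nef Hodge bundle maps generically onto $\pi_*(K|_{S_i+S_j})$. Hence $S_i\cdot S_j\leq K\cdot(S_i+S_j)$, and $(S_i-S_j)^2\geq-3K\cdot(S_i+S_j)$. The mixed terms of $\Delta^2$ have average zero. Thus on average
\begin{equation}\label{eq:lower}
8\deg R\pi_*L\,\geq\,\delta_h-4\lambda-3\varpi\,.
\end{equation}

\emph{Upper bound.} Let $h$ be the common rank of $\pi_*L$ and $\pi_*(K-L)$. By Proposition~\ref{prop:generic}~(ii) we have $1\leq h\leq r+O(1)$. Differentiation of functions along the fibers is a connection $L\to L\otimes\cO(K+S)$ that kills the canonical section $\mathbf{1}$ of~$L$. Take sections $x_0,x_1,\dots$ as in Lemma~\ref{le:sections}~(iii), the same for all signs. Evaluating derivatives defines a complex
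\[
\cK=\Bigl[R\pi_*L\longrightarrow\bigoplus_{j=1}^{h-1}x_j^*(L+K+S)\Bigr],
\]
locally represented by a map of vector bundles in degrees zero and one. As the $x_j$ are general, $H^0(\cK)$ is the trivial bundle spanned by~$\mathbf{1}$. The sheaf $H^1(\cK)$ surjects onto $R^1\pi_*L$ with torsion kernel. Let $\theta$ be the length of its torsion. By duality,
\[
\deg R\pi_*L=\sum_{j=1}^{h-1}(L+K+S)\cdot x_j+\deg\pi_*(K-L)-\theta\,.
\]
Evaluation at $x_0,\dots,x_{h-1}$ gives $\deg\pi_*(K-L)\leq\sum_{j=0}^{h-1}(K-L)\cdot x_j$. Therefore
\begin{equation}\label{eq:upper}
\deg R\pi_*L\,\leq\,\xi/2-\Delta\cdot x_0-\theta+O(\ep\Lambda)\,,
\end{equation}
and $\Delta\cdot x_0$ has non-negative average. In view of \eqref{eq:lower} and \eqref{eq:upper}, it remains to prove that
\[
\theta\,\geq\, v/2+gp/4\,.
\]

Consider a fiber of $\pi$ with local parameter~$t$. Let $c(j)$ be the number of connected components of the union of the $C$ with $\varphi(C)\leq2j$. If $2j$ falls in a level passage, then $c(j)$ is the number of top vertices of the corresponding two-level graph. So the contribution of this fiber to $v$ is $2\sum_{j\geq0}(c(j)-1)$.

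Modulo $t^{j+1}$ the section $\mathbf{1}$ is supported on that union. It splits into $c(j)$ sections $\mathbf{1}_A$, one for each connected component $A$, and each is killed by the connection. The sections $t^{k-1-j}\mathbf{1}_A$ for $0\leq j<k$ thus lie in $H^0(\cK/t^k)$. They are linearly independent over $\bC$, as one sees at the generic points of the components. For large $k$ the dimension of $H^0(\cK/t^k)$ is $k$ plus the local contribution to~$\theta$. That contribution is therefore at least $\sum_j(c(j)-1)$, which accounts for $v/2$.

Finally let $b\in\Pi$. On the limit curve, $\sum\alpha_iz_i$ contains the pullback of a divisor of degree at least $(g-1-n)/2$ from the quotient by the involution. So it has at least $g/3$ sections. The family becomes smooth after a base change of order $\ord(\tau_b)$, and then $R^1\pi_*L$ has torsion of length at least $g/3-h\geq g/4$ at this point. These fibers do not contribute to $v$, and they account for $gp/4$.
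\end{proof}

\section{The contribution of automorphisms}\label{sec:ages}

To pass from $K_Y+\partial$ to $K_Y$ we have to pay one unit for each point of $B\cap\partial$. Following \cite[Section~5.4]{CCM}, let $R_\Gamma=\sum_e w_e/p_e$ with the following weights. We have $w_e=\frac12$ for a non-separating edge and $w_e=1$ for a rational bottom tail. We have $w_e=4$ if $e$ is the only edge and one of its ends has genus one, and $w_e=2$ for all other separating edges. Then $\ell_\Gamma R_\Gamma\geq1$ for all $\Gamma$, and $\ell_\Gamma R_\Gamma\geq2$ if some edge separates two subcurves of positive genus.

Let $c_b$ be the local intersection number at $b$ of $B$ with $D_h+\sum\ell_\Gamma R_\Gamma D_\Gamma$. An edge contributes $\ell_\Gamma/p_e$ to the corresponding boundary class, so
\begin{equation}\label{eq:cb}
\sum_bc_b\,\leq\,\tfrac12(\delta_{\irr}+\delta_h)+4\,\delta_{\sep}+\delta_{\rt}\,.
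\end{equation}

\begin{prop}\label{prop:local}
\begin{itemize}
\item[(i)] All but $O(\Lambda/g)$ points $b\in B\cap\partial$ satisfy $a_b+c_b\geq1$.
\item[(ii)] The number of points $b\in B\cap\partial$ with $a_b\leq2$ is $O(\Lambda)$.
\end{itemize}
\end{prop}

We need the following result of \cite[Propositions~2.2, 2.5, 4.11 and~5.11]{CCM}, for a non-hyperelliptic component in genus at least three. Let $\tau\neq1$ be an element of an isotropy group. Suppose that it acts on the level parameter $t_j$ by $\exp(2\pi i\,s_j)$ with $0\leq s_j<1$, and let $\Gamma_j$ be the graph of the $j$-th level passage. Then either
\begin{equation}\label{eq:CCM}
\sum_js_j\,\ell_{\Gamma_j}R_{\Gamma_j}+\age\bigl(\tau|_{\bA_{\rel}\times\bC_{\hor}}\bigr)\,\geq\,1\,,
\end{equation}
or $\tau$ is a reflection of order two. In the second case its mirror is the closure of a divisor of hyperelliptic curves, or a boundary divisor of one of the types called HBT, HTB and HBB in loc.\ cit. Inspecting these three types, one sees that every mirror is of one of two kinds:
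\begin{itemize}
\item[(M1)] a component of some $D_\Gamma$ with an edge separating two subcurves of positive genus;
\item[(M2)] a divisor whose unpointed stable curves are limits of hyperelliptic curves.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
(i) We normalize orders along $B$ so that $t$ has order one. If $\tau_b=1$, the limit lies in the boundary and the boundary coordinates have positive integral orders. Then $c_b\geq1$.

In general the order of $t_j$ is at least $s_j$. Consider a cycle of $k$ horizontal parameters on which $\tau_b^k$ acts by $\exp(2\pi i\beta)$, with $0\leq\beta<1$. It contributes $\beta+(k-1)/2$ to the age in~\eqref{eq:CCM}. The orders of these parameters add up to at least~$\beta$, and their logarithmic differentials contribute $(k-1)/2$ to~$a_b$. The age on $\bA_{\rel}$ is part of $a_b$ as well. So \eqref{eq:CCM} implies $a_b+c_b\geq1$.

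If $\tau_b$ is a reflection, then $B$ meets the mirror with multiplicity at least~$\frac12$. In case (M1) this gives $c_b\geq1$. Along a divisor of kind (M2) the map $\Sym^2\pi_*K\to\pi_*K^{\otimes2}$ has corank at least $g-2$, so its maximal minors vanish there to at least that order. On $B'$ this map is generically surjective, its source is nef, and its target has degree at most $13\lambda$. So $B$ meets these divisors in total degree at most $13\lambda/(g-2)$.

(ii) By the description~\eqref{eq:frame} of the frame, the eigenvalues of $\tau_b$ on $\cE$ are those of the local monodromy on the rational spaces $W_i/W_{i+1}$, multiplied by a root of unity depending only on~$i$. Suppose that the monodromy has an eigenvalue of order~$m$. Then all $\phi(m)$ primitive $m$-th roots of unity occur on one of these spaces, where $\phi$ is Euler's function. Their sum has absolute value at most one, so
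\[
2\pi a_b\,\geq\,\sum_j(1-\cos2\pi a_j)\,\geq\,\phi(m)-1\,.
\]
Hence there is an absolute constant $M$ such that, if $a_b\leq2$, the $M$-th power of the monodromy is unipotent. The family then has stable reduction after a base change of order~$M$.

If the pointed limit curve is singular, then $b$ contributes at least $1/M$ to $\delta+\delta_{\rt}$. This degree is $O(\Lambda)$ by Lemma~\ref{le:sections}~(i).

If the limit curve is smooth, then $\tau_b\neq1$ has order dividing $M$, and its fixed locus in $\cP$ has codimension at most $2M$. Proposition~\ref{prop:generic}~(i), applied to this fixed locus, shows that it lies in a Prym locus. By Lemma~\ref{le:prym} the numbers $\gamma$ and $n$ are bounded, so $b\in\Pi$. Now $\xi\leq\lambda$ because the Hodge bundle is nef, and \eqref{eq:W} gives $p=O(\Lambda/g)$. There are at most $Mp$ such points.
\end{proof}

\section{Proof of general type}\label{sec:gentype}

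Both theorems follow from one estimate.

\begin{prop}\label{prop:final}
There is an absolute constant $\beta>0$ such that every test curve satisfies
\[
K_Y\cdot B\,\geq\,\frac{\Lambda}{10}+\beta s\,,\qquad\text{where } s=\partial\cdot B\,.
\]
\end{prop}

\begin{proof}
In~\eqref{eq:Klog} bound $\xi-v$ by one quarter of~\eqref{eq:W}, and then use $\frac74$ times~\eqref{eq:BN}. This gives
\begin{align*}
K^{\log}\cdot B&\,\geq\,11\lambda-\delta+\tfrac14\delta_h+\tfrac14\varpi+\delta_{\rt}-O(\ep\Lambda)\\
&\,\geq\,\tfrac12\lambda+\tfrac14\varpi+\tfrac34\delta_{\irr}+\tfrac14\delta_h+9\,\delta_{\sep}+\delta_{\rt}-O(\ep\Lambda)\,.
\end{align*}
Since $\delta_h\leq\delta_{\irr}$, inequality~\eqref{eq:cb} shows that the last expression is at least $\Lambda/4+\sum c_b-O(\ep\Lambda)$.

Write $s=s_1+s_2$, where $s_2$ counts the points with $a_b>2$. By Proposition~\ref{prop:local}~(i),
\[
K^{\log}\cdot B+\sum_ba_b\,\geq\,\Lambda/4+s+s_2-O(\ep\Lambda)\,.
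\]
By Proposition~\ref{prop:local}~(ii) we have $s_1=O(\Lambda)$. So the right-hand side is at least $\Lambda/9+(1+2\beta)s$ for an absolute $\beta>0$. Now apply Proposition~\ref{prop:restrict} and subtract~$s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covgen}]
We use the rigidity argument of \cite[Section~2]{Far}. Consider a family of curves of genus $h$ covering $Z$, with a base of dimension $\dim Z-1$. Its very general fiber $B$ is a test curve on a smooth projective model $Y$ of the total space. By Proposition~\ref{prop:final} we have $2h-2>\beta s$.

A fixed curve of genus $h$ with $s$ punctures admits only finitely many non-constant maps to the stack $\cM_{g,n}$ \cite{IS}. Hence $\dim Z-1\leq3h+s\leq(3+2/\beta)h$, while $\dim Z\geq2g-1-r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (ii) is Lemma~\ref{le:prym}. For (i), let $Y_0$ be a smooth projective model of $Z$ that maps to the coarse space of $\ol{\cM}_{g,n}$, and let $d=\dim Z$. Here $\Lambda$ denotes again the nef and big class on $Y_0$. By Theorem~\ref{thm:covgen} the variety $Y_0$ is not uniruled, so $K_{Y_0}$ is pseudo-effective \cite{BDPP}.

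For rational $t>0$ the class $K_{Y_0}+t\Lambda$ is big, and by \cite{BCHM} it has a log canonical model. Let $Y$ be a common resolution of $Y_0$ and this model, and let $A$ be the pullback of the ample class. General complete intersection curves of multiples of $A$ are test curves on $Y$, and they avoid all divisors contracted in the model. Proposition~\ref{prop:final} and the Khovanskii--Teissier inequality give
\[
A^d=(K_Y+t\Lambda)\cdot A^{d-1}\,\geq\,\tfrac1{10}\,\Lambda\cdot A^{d-1}\,\geq\,\tfrac1{10}\,(\Lambda^d)^{1/d}(A^d)^{(d-1)/d}\,.
\]
Thus $\vol(K_{Y_0}+t\Lambda)=A^d\geq10^{-d}\Lambda^d$ for all $t>0$. By continuity of the volume, $K_{Y_0}$ is big.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
The Prym loci of the minimal stratum come from quadratic differentials of type $(2g-3,-1^{2g+1-4\gamma})$ in genus~$\gamma$. By Lemma~\ref{le:prym} they have codimension $2\gamma$, and by \cite{Lan} their spin parity is $\lfloor(g+1)/2\rfloor-\gamma$ modulo two. For $\gamma=0$ we get the hyperelliptic component. For $\gamma=1,2$ the loci are non-empty, and their curves are not hyperelliptic by the Castelnuovo--Severi inequality. As the stratum has dimension $2g-1$, the claims follow from Theorem~\ref{thm:main}.
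\end{proof}

\end{document}
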